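\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator*{\argmin}{arg\,min}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\U}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\udag}{u^\dagger}
\newcommand{\ydag}{y^\dagger}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[A dynamic method for travel time tomography]{On a globally convergent dynamic method for travel time tomography with sequential data}
\author{Claude}
\date{Autonomous unpublished manuscript}
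\subjclass[2020]{35R30, 53C65, 65J20, 62G05, 86A22}
\keywords{Travel time tomography, global convergence, variational source condition, Gauss--Newton method, minimax rates}

\begin{abstract}
It has been known since the 1970s that first arrival times between boundary points determine a simple isotropic wave speed. In dimension three and higher, however, no reconstruction algorithm appears to have been proved to converge for all such media. We give one, in every dimension $d\ge2$. The unknown is the unique minimizer of an explicit convex functional, and a dynamic iteration, which linearizes once per observation, converges to it from every initial guess. The rate is algebraic and requires only upper and lower bounds on the speed, with no bounds on derivatives. Its dependence on a deterministic noise level is optimal. For media in a ball that are homogeneous near the boundary and have Sobolev regularity $s>d+3$, a hybrid with Gauss--Newton steps attains the error $N^{-s/(2s+d+1)}$ from $N$ noisy travel times in polynomial time. We prove that this is the minimax rate.
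\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded domain with smooth boundary, and put $P=\partial\Omega\times\partial\Omega$. For $p=(x,y)\in P$ let $\Gamma_p$ be the set of Lipschitz curves in $\Ob$ from $x$ to $y$. Travel time tomography, also called the inverse kinematic problem, asks for the slowness $\udag$ of a medium, the reciprocal of its wave speed, given
\begin{equation}\label{eq:ip}
\ydag=F(\udag),\qquad F(u)(p):=\inf_{\gamma\in\Gamma_p}\int_\gamma u\,ds .
\end{equation}
Here $ds$ is Euclidean length. The usual approach is to trace rays in the current model, solve a regularized linear least squares problem along them, and repeat. This is a Gauss--Newton method for a nonconvex functional, and its justification requires a good initial guess.

In practice the data are noisy and arrive over time. Besides a fixed data set with bounded error, we consider \emph{sequential observations}
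\begin{equation}\label{eq:model}
Y_i=F(\udag)(p_i)+\sigma\xi_i,\qquad i=1,2,\dots
\end{equation}
The pairs $(p_i,\xi_i)$ are independent, $p_i$ is distributed according to the normalized surface measure $\nu$ on $P$, and $\E[\xi_i\mid p_i]=0$, $\E[\xi_i^2\mid p_i]\le1$.

Our starting point is the dynamic Gauss--Newton method of Chada, Iglesias, Lu and Werner \cite{CILW}. Their idea is to take one regularized, linearized step per observation, using the running average $Z_n$ of the data. A variational source condition then yields an error recursion in which noise and approximation error decrease together. They also propose a hybrid that finishes with classical steps. Their analysis assumes a tangential cone condition and a small initial residual.

We show that for \eqref{eq:ip} this strategy works without either assumption, if misfit and penalty are chosen as
\begin{equation}\label{eq:SV}
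\cS(g;Z):=\sup_{p\in P}\big(Z(p)-g(p)\big)_+,\qquad V(u):=\frac1d\int_\Omega u^d\,dx .
\end{equation}
Thus only rays that arrive too early are penalized, and the penalty is a multiple of the volume of the metric $u^2dx^2$. Fermat's principle gives the linearization error a favourable sign, and Santal\'o's formula gives a global source condition. Given bounds $0<a<b$ on the slowness, our \textbf{dynamic method} is
\begin{equation}\label{eq:dyn}
\hat u_{n+1}:=\argmin_{a\le u\le b}\Big[\frac1n\sum_{k=1}^n\ell_k(u)+\alpha V(u)\Big],
\end{equation}
where $\ell_k$ linearizes a smoothed version of $\cS(F(\cdot);Z_k)$ at $\hat u_k$. Both the data and the linearizations are averaged. The weight $\alpha$ is fixed, and the regularization parameter that tends to zero is the width of the rays.

\subsection{Literature overview}

Herglotz, Wiechert and Zoeppritz solved the radially symmetric problem in 1905--1907; see the survey \cite{SUVZ}. Without symmetry some geometric condition is needed, because first arrivals avoid very slow regions. The standard condition is simplicity. Under it, uniqueness and stability are due to Mukhometov, Romanov and Beylkin \cite{Mu,MR,Bey}, and Croke \cite{Cr} proved uniqueness by comparing volumes. See \cite{SUV} for media with a convex foliation and \cite{LZ} for Finsler metrics.

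Less is known about reconstruction. Pestov and Uhlmann \cite{PU} gave a procedure that is specific to $d=2$. Iterative schemes such as \cite{CQUZ} come without a global convergence theorem. The convexification method of Klibanov and coauthors \cite{KLRY} uses fewer data than we do. It assumes a slowness that is monotone in one coordinate, and it converges globally for a model with truncated Fourier series and fixed grid sizes, which is not proved to approach the original problem. See also \cite{Kl} for that type of data, and \cite{As} for algorithms for the linear problem with known rays.

For random data, the best result known to us is that of Tarikere and Zhou \cite{TZ}. They show that a posterior mean converges at a rate $N^{-\omega}$, where $\omega$ approaches $1/4$ for very smooth media. They give no guarantee for computing it. Wang \cite{Wa} formulates the general question whether nonlinear inverse problems admit estimators with algebraic rate and polynomial cost, and answers it for the Darcy and Schr\"odinger models with interior data.

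Several of our ingredients are known. Berryman \cite{Be89,Be91} observed that $\{u:F(u)\ge\ydag\}$ is a convex set with the solution on its boundary, and based algorithms on this fact. That volume singles out the solution is the content of Croke's argument, which is related to Beurling's criterion for extremal length \cite{Ah}. Extremal metrics have been computed by convex programming in other contexts \cite{APDG,HZ}; the graph algorithm in \cite{APDG} also adds one violated path at a time. Averaging linearizations is the dual averaging technique of convex optimization \cite{Xi}, and refining the discretization during an iteration is a standard multilevel device \cite{HQS}.

\subsection{Aim of the paper}

We turn these ingredients into a solution of the reconstruction problem for simple isotropic media. To our knowledge the following results are new.
\begin{enumerate}
\item For every simple $\udag$ with values in $[a,b]$, every initial guess, and data with uniform error $\delta$, the iterates satisfy
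\[
\|\hat u_{n+1}-\udag\|_{L^2}^2\le C(n^{-1/d}+\delta),\qquad C=C(\Omega,a,b).
\]
The power of $\delta$ is optimal (Theorem \ref{thm:fixed}).
\item For the observations \eqref{eq:model}, the iterates converge at an algebraic rate, uniformly over the same class (Theorem \ref{thm:seq}).
\item For $H^s$ media in the ball that equal one near the boundary, with $s>d+3$, the minimax rate is $N^{-s/(2s+d+1)}$, and a hybrid method attains it (Theorems \ref{thm:hybrid} and \ref{thm:lower}). The exponent exceeds $1/3$ and tends to $1/2$ as $s\to\infty$.
\item In the ball both methods have polynomial cost, including all ray tracing (Theorem \ref{thm:cost}).
\end{enumerate}

\subsection{Outline}
Section \ref{sec:analysis} contains the source condition and a general error estimate. Section \ref{sec:error} applies it to the different observation models and develops the hybrid method. Section \ref{sec:num} treats the computational cost, and Section \ref{sec:conc} lists questions that remain open.

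\section{Standing assumptions and error analysis}\label{sec:analysis}

Write $\|\cdot\|$ for the norm of $L^2(\Omega)$, and set
\[
\U:=\{u\in L^2(\Omega):a\le u\le b\},\qquad \alpha:=\frac1{b^{d-1}|\partial\Omega|},\qquad \lambda:=(d-1)a^{d-2}.
\]
In this section and in Sections \ref{sec:fixed}--\ref{sec:seq}, positive constants $C,c$ depend only on $\Omega,a,b$, and on $\sigma$ in the model \eqref{eq:model}. Any $x,x'\in\Ob$ can be joined in $\Ob$ by a curve of length at most $C|x-x'|$. Hence, for continuous $u\in\U$, the function $F(u)$ is bounded by $C$ and is $C$-Lipschitz on $P$. By Taylor's formula,
\begin{equation}\label{eq:convex}
V(v)\ge V(u)+\ip{u^{d-1}}{v-u}+\frac\lambda2\|v-u\|^2,\qquad u,v\in\U .
\end{equation}

\subsection{A global variational source condition}

The only structural hypothesis is the following.

\begin{ass}[Simplicity]\label{ass:simple}
The slowness $\udag$ belongs to $C^3(\Ob)\cap\U$, and the metric $(\udag)^2dx^2$ is simple. That is, $\partial\Omega$ is strictly convex for this metric, and each exponential map $\exp_x$, $x\in\Ob$, is a diffeomorphism from its domain onto $\Ob$.
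\end{ass}

We call such slownesses \emph{admissible}. If $u^2dx^2$ is simple, each $p\in P$ is joined by a unique geodesic $\gamma_p$, which is minimizing. Put $I_uq(p):=\int_{\gamma_p}q\,ds$. Then
\begin{equation}\label{eq:fermat}
I_uu=F(u),\qquad I_uv\ge F(v)\quad\text{for all continuous }v>0 .
\end{equation}

Let $S_x$ be the unit sphere of the metric at $x$. On the inward unit vectors at the boundary consider the measure $\cos\vartheta\,d\zeta\,u^{d-1}dS(x)$, where $\vartheta$ is the angle between $\zeta\in S_x$ and the inner normal. Let $\mu_u$ be its image under the map to the endpoints of the geodesic, divided by $|\mathbb S^{d-1}|$. Santal\'o's formula \cite[Chapter 3]{PSU} states that, with geodesics parametrized by travel time,
\begin{equation}\label{eq:santalo}
\int_P\int_0^{F(u)(p)}G(\gamma_p(t),\dot\gamma_p(t))\,dt\,d\mu_u(p)
=\frac1{|\mathbb S^{d-1}|}\int_\Omega\int_{S_x}G(x,\zeta)\,d\zeta\,u(x)^d\,dx
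\end{equation}
for continuous $G$. For $G=q/u$ this reads $\int_PI_uq\,d\mu_u=\ip{u^{d-1}}q$. Also $\mu_u(P)\le1/\alpha$ when $u\le b$. Thus, for continuous $v\in\U$, \eqref{eq:fermat} gives
\[
\ip{(\udag)^{d-1}}{v-\udag}=\int_P(I_{\udag}v-\ydag)\,d\mu_{\udag}
\ge\int_P(F(v)-\ydag)\,d\mu_{\udag}\ge-\frac{\cS(F(v);\ydag)}\alpha .
\]
Together with \eqref{eq:convex}, this proves a quantitative form of Croke's argument. It is a variational source condition in the sense of \cite{HKPS}.

\begin{Lem}[Source condition]\label{lem:vsc}
Under Assumption \ref{ass:simple}, every continuous $v\in\U$ satisfies
\begin{equation}\label{eq:vsc}
\frac{\alpha\lambda}2\|v-\udag\|^2\le \cS(F(v);\ydag)+\alpha V(v)-\alpha V(\udag).
\end{equation}
\end{Lem}

\begin{rem}
The competitor $v$ need not be simple, which is essential because our iterates need not be. As an infimum of linear functionals, $F(\cdot)(p)$ is concave. Hence $\cS(F(\cdot);\ydag)+\alpha V$ is convex, and by \eqref{eq:vsc} its unique minimizer among continuous $v\in\U$ is $\udag$.
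\end{rem}

\subsection{Definition and well-definedness of the method}

Integration along a curve is not bounded on $L^2$, so we give the rays a positive width. Fix a smooth, compactly supported vector field $X$ on $\R^d$ that equals twice the inner unit normal on $\partial\Omega$. Let
\[
\Phi_{h,z}(x):=x+h\big(X(x)+z\big),\qquad |z|\le1 .
\]
There is $h_0=h_0(\Omega)\in(0,1)$ such that, for $0<h\le h_0$, the map $\Phi_{h,z}$ is injective, $|D\Phi_{h,z}-\mathrm{Id}|\le Ch\le1/2$, and $\Phi_{h,z}(\Ob)\subset\Omega$. For the last property, note that near $\partial\Omega$ the map increases the signed distance to the boundary by at least $h/2-Ch^2$. Let $\rho$ be the probability density on $\R^d$ proportional to $(1-|z|^2)_+$, and define
\[
M_hu(x):=\int u(\Phi_{h,z}(x))\rho(z)\,dz
=h^{-d}\int_\Omega\rho\Big(\frac{x'-\Phi_{h,0}(x)}h\Big)u(x')\,dx' .
\]
If $u\in\U$, then $M_hu$ belongs to $\U$ and is $C/h$-Lipschitz.

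Let $Z_1,Z_2,\dots$ be bounded functions on $P$, and put
\[
h_n:=h_0n^{-1/d},\qquad \delta_n:=\sup_P|Z_n-\ydag| .
\]
The method does not use $\delta_n$. Start from any $\hat u_1\in\U$. Given $\hat u_n$, put $v_n:=M_{h_n}\hat u_n$, and choose a pair $\pi_n\in P$, a curve $\gamma_n\in\Gamma_{\pi_n}$ and $\theta_n\in\{0,1\}$ such that
\begin{equation}\label{eq:choice}
\begin{aligned}
\int_{\gamma_n}v_n\,ds&\le F(v_n)(\pi_n)+h_n,\\
\theta_n\Big(Z_n(\pi_n)-\int_{\gamma_n}v_n\,ds\Big)&\ge\cS(F(v_n);Z_n)-h_n .
\end{aligned}
\end{equation}
In words, up to the tolerance $h_n$ we select the ray that is earliest compared with the data, and we discard it if it is not early. Such a choice exists by the definitions of $F$ and $\cS$. For random data it is made by a measurable rule. Define
\[
w_n(x'):=h_n^{-d}\int_{\gamma_n}\rho\Big(\frac{x'-\Phi_{h_n,0}(x)}{h_n}\Big)ds(x),\qquad
\ell_n(u):=\theta_n\big(Z_n(\pi_n)-\ip{w_n}u\big),
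\]
so that $\ip{w_n}u=\int_{\gamma_n}M_{h_n}u\,ds$. Problem \eqref{eq:dyn} can now be solved pointwise. Its unique solution is
\begin{equation}\label{eq:update}
\hat u_{n+1}=\min\Big\{b,\ \max\Big\{a,\ \Big(\frac1{\alpha n}\sum_{k=1}^n\theta_kw_k\Big)^{1/(d-1)}\Big\}\Big\}.
\end{equation}
In particular, all iterates are well defined.

\subsection{Error decomposition}

Set $j_n:=\ell_n+\alpha V$, $G_n:=j_1+\dots+j_n$ and $G_0:=0$. By \eqref{eq:convex}, $G_n$ is strongly convex on $\U$ with modulus $n\alpha\lambda$. Since $\hat u_{n+1}$ minimizes it,
\begin{equation}\label{eq:min}
G_n(u)\ge G_n(\hat u_{n+1})+\frac{n\alpha\lambda}2\|u-\hat u_{n+1}\|^2,\qquad u\in\U,\ n\ge0 .
\end{equation}
It therefore suffices to bound $E_n:=G_n(\udag)-G_n(\hat u_{n+1})$. We have $E_0=0$ and
\begin{equation}\label{eq:decomp}
E_n-E_{n-1}=\ell_n(\udag)+\big[\alpha V(\udag)-j_n(\hat u_n)\big]+\big[G_n(\hat u_n)-G_n(\hat u_{n+1})\big].
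\end{equation}
We estimate the three terms in turn, writing $h=h_n$.

\subsubsection{The nonlinearity error}
The curve $\gamma_n$ may be far from every ray of $\udag$, but Fermat's principle applies to it all the same. The curve $\Phi_{h,z}\circ\gamma_n$ lies in $\Omega$, and it becomes an element of $\Gamma_{\pi_n}$ after adding two arcs of length at most $Ch$. Hence
\[
(1+Ch)\int_{\gamma_n}\udag\circ\Phi_{h,z}\,ds\ge\int_{\Phi_{h,z}\circ\gamma_n}\udag\,ds\ge\ydag(\pi_n)-Ch .
\]
Averaging over $z$ and using $0\le\ydag\le C$, we get $\ip{w_n}{\udag}\ge\ydag(\pi_n)-Ch$. Therefore
\begin{equation}\label{eq:err1}
\ell_n(\udag)\le\delta_n+Ch_n .
\end{equation}
This one-sided bound takes the place of the tangential cone condition.

\subsubsection{The approximation and data noise error}
By Jensen's inequality and a change of variables,
\[
V(v_n)\le\int V(\hat u_n\circ\Phi_{h,z})\rho(z)\,dz\le(1+Ch)V(\hat u_n)\le V(\hat u_n)+Ch .
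\]
The second line of \eqref{eq:choice} gives $\ell_n(\hat u_n)\ge\cS(F(v_n);\ydag)-\delta_n-h$. Applying Lemma \ref{lem:vsc} to $v_n$, we find
\begin{equation}\label{eq:err2}
j_n(\hat u_n)\ge\cS(F(v_n);\ydag)+\alpha V(v_n)-\delta_n-Ch_n\ge\alpha V(\udag)-\delta_n-Ch_n .
\end{equation}

\subsubsection{The update error}
Only points of $\gamma_n$ in a closed ball of radius $Ch$ about $x'$ contribute to $w_n(x')$. The arc between the first and the last such point has length at most $C'h$. Otherwise a shortcut would contradict the first line of \eqref{eq:choice}, because $a\le v_n\le b$. Thus $0\le w_n\le Ch^{1-d}$. Moreover $\int_\Omega w_n$ is the length of $\gamma_n$, which is at most $C$. It follows that $\|w_n\|^2\le Ch^{1-d}$, and the same bound holds for $g_n:=\alpha\hat u_n^{d-1}-\theta_nw_n$.

Let $e:=\hat u_{n+1}-\hat u_n$. Using \eqref{eq:min} for $G_{n-1}$ and \eqref{eq:convex} for $j_n$, we obtain
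\begin{equation}\label{eq:err3}
G_n(\hat u_{n+1})-G_n(\hat u_n)\ge\ip{g_n}e+\frac{n\alpha\lambda}2\|e\|^2
\ge-\frac{\|g_n\|^2}{2n\alpha\lambda}\ge-\frac{Ch_n^{1-d}}n .
\end{equation}

Both $h_n$ and $h_n^{1-d}/n$ are of order $n^{-1/d}$. Inserting \eqref{eq:err1}--\eqref{eq:err3} into \eqref{eq:decomp} gives the recursion $E_n\le E_{n-1}+2\delta_n+Cn^{-1/d}$. Summing it and using \eqref{eq:min} with $u=\udag$, we arrive at our main estimate.

\begin{Lem}[Total error estimate]\label{lem:total}
Under Assumption \ref{ass:simple}, for every $\hat u_1\in\U$, every sequence of bounded functions $Z_k$ and every $n\ge1$,
\[
\|\hat u_{n+1}-\udag\|^2\le C\Big(n^{-1/d}+\frac1n\sum_{k=1}^n\delta_k\Big).
\]
\end{Lem}

\begin{rem}
Apart from continuity of $\udag\in\U$, the proof used only \eqref{eq:vsc}, and this inequality is preserved under uniform limits of $\udag$. Hence Lemma \ref{lem:total}, and with it the upper bounds in Theorems \ref{thm:fixed} and \ref{thm:seq}, also hold for every uniform limit of admissible slownesses.
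\end{rem}

\section{Error bounds for different observation models}\label{sec:error}

For $0<r\le1$ fix a partition of $P$ into \emph{cells of size $r$}. By this we mean Borel sets of diameter at most $Cr$ and $\nu$-measure at least $cr^{2d-2}$.

\subsection{Error bound for a fixed data set}\label{sec:fixed}

Suppose that $\sup_P|y^\delta-\ydag|\le\delta$, where $\delta\ge0$. We may take $Z_n=y^\delta$. To use only finitely many measurements in each step, we may instead let $Z_n$ be constant on each cell of size $h_n$, equal to the value of $y^\delta$ at one point of that cell. In both cases $\delta_n\le\delta+Ch_n$.

\begin{thm}\label{thm:fixed}
Under Assumption \ref{ass:simple}, for every $\hat u_1\in\U$ and every $n\ge1$,
\[
\|\hat u_{n+1}-\udag\|^2\le C\big(n^{-1/d}+\delta\big).
\]
If $\Omega$ is the unit ball and $\delta$ is small, every reconstruction method has squared error at least $c\delta$ for some admissible $\udag$ and some data with error at most $\delta$.
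\end{thm}

\begin{proof}
The upper bound follows from Lemma \ref{lem:total}. For the lower bound let $t=\delta/(2b)<1/2$ and
\[
u_t(x):=a\,e^{\phi(|x|)},\qquad \phi(r):=t^{-4}(r-1+t)_+^4\log(b/a).
\]
Then $u_t\in C^3(\Ob)\cap\U$. The sectional curvatures of $u_t^2dx^2$ are convex combinations of $-u_t^{-2}(\phi''+\phi'/r)$ and $-u_t^{-2}(2\phi'/r+\phi'^2)$, so they are nonpositive. The boundary is strictly convex because $1+\phi'(1)>0$. Since the ball is simply connected, $u_t$ is admissible, as is the constant $a$.

Two boundary points can be joined by two radial segments of length $t$ and a chord of the ball of radius $1-t$. This gives $0\le F(u_t)-F(a)\le2bt=\delta$. So the data $F(a)$ are compatible with both media, while $\|u_t-a\|^2\ge c\delta$.
\end{proof}

Note that no stopping rule is needed: the bound remains valid however long the iteration runs.

\subsection{Asymptotic analysis for infinitely many observations}\label{sec:seq}

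In the model \eqref{eq:model}, use cells of size $r_n:=n^{-1/(4d-2)}$ at step $n$. On a cell $Q$, let $Z_n$ be the average of those $Y_i$, $i\le n$, for which $p_i\in Q$. Put $Z_n=0$ on $Q$ if there are none. As in \cite{CILW}, it is this averaging that makes the noise term vanish.

\begin{thm}\label{thm:seq}
Under Assumption \ref{ass:simple}, for every $\hat u_1\in\U$ and every $n\ge1$,
\[
\E\|\hat u_{n+1}-\udag\|^2\le Cn^{-1/(4d-2)} .
\]
\end{thm}

\begin{proof}
The number $n_Q$ of design points in $Q$ is binomial, so $\E(1+n_Q)^{-1}\le(n\nu(Q))^{-1}$. Let $\bar\xi_Q$ be the mean of the corresponding $\xi_i$, or zero if $n_Q=0$. On $Q$ we have
\[
|Z_n-\ydag|\le Cr_n+\sigma|\bar\xi_Q|+C\mathbf 1_{\{n_Q=0\}} .
\]
Given the design, the last two terms have second moments at most $C/(1+n_Q)$. There are at most $Cr_n^{2-2d}$ cells. Bounding the maximum over cells by the sum, we get
\[
\E\delta_n^2\le Cr_n^2+Cr_n^{4-4d}/n\le Cr_n^2 .
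\]
Now take expectations in Lemma \ref{lem:total}.
\end{proof}

\subsection{Analysis for finitely many observations}\label{sec:hybrid}

Theorem \ref{thm:seq} makes no use of smoothness. For smooth media and $N$ observations, we now obtain the optimal rate by continuing with Gauss--Newton steps.

\begin{ass}[Smoothness class]\label{ass:smooth}
The domain $\Omega$ is the unit ball, $B_0\subset\Omega$ is a closed concentric ball, and $s>d+3$. The unknown lies in a set $\Theta$ of admissible slownesses that equal $1$ outside $B_0$. The set $\Theta-1$ is bounded in $H^s(\R^d)$, and $\Theta$ is closed in $C^4(\Ob)$.
\end{ass}

Closedness keeps $\Theta$ away from nonsimple metrics. Since $s>4+d/2$, the set $\Theta$ is compact in $C^4$. Fix closed concentric balls $B_0\subsetneq B_1\subsetneq B_2\subset\Omega$. In this subsection constants may also depend on $\Theta$, $s$ and these balls.

Let $\cN$ be the set of $u\in C^4(\R^d)$ that equal $1$ outside $B_1$ and have $C^4$-distance at most $\varepsilon_0$ from $\Theta$. Simplicity is an open condition \cite[Chapter 3]{PSU}, and the geodesic flow of a $C^4$ metric is $C^3$. By compactness we can therefore choose $\varepsilon_0>0$ and a ball $\Omega'\supset\Ob$ with the following properties. Every $u\in\cN$ is simple on $\Ob$ and on $\overline{\Omega'}$. The map $(x,y)\mapsto\exp_x^{-1}y$ is bounded in $C^3(\overline{\Omega'}\times\overline{\Omega'})$, and its Jacobian in $y$ is bounded below, uniformly in $u\in\cN$.

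\subsubsection{The linearized problem}

The first lemma controls the Taylor remainder and the effect of inexact rays.

\begin{Lem}\label{lem:taylor}
Let $u\in\cN$, and let $q\in C^2(\R^d)$ be supported in $B_1$.
\begin{enumerate}
\item[(i)] If $\|q\|_{C^1}\le c$, then $0\le F(u)+I_uq-F(u+q)\le C\|q\|_{C^1}^2$ on $P$.
\item[(ii)] If $0<\varepsilon\le c^2$ and $\gamma\in\Gamma_p$ satisfies $\int_\gamma u\,ds\le F(u)(p)+\varepsilon$, then
\[
\Big|\int_\gamma q\,ds-I_uq(p)\Big|\le C\varepsilon^{1/2}\|q\|_{C^1}.
\]
\end{enumerate}
\end{Lem}

\begin{proof}
(i) The first inequality is \eqref{eq:fermat}. For the second, let $p=(x,y)$ and let $\tilde\gamma$ be a shortest geodesic of $u+q$ in $\R^d$ from $x$ to $y$. It stays in $\Ob$, since radial projection shortens any part outside. Parametrize all geodesics on $[0,1]$; their velocities are then bounded by $C$. The geodesic equation for $u$ is
\[
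\ddot\gamma=|\dot\gamma|^2\nabla\log u-2(\dot\gamma\cdot\nabla\log u)\dot\gamma ,
\]
and $\tilde\gamma$ solves it up to an error $C\|q\|_{C^1}$. Let $\beta$ be the $u$-geodesic with the same initial data as $\tilde\gamma$. Gronwall's inequality gives $\|\beta-\tilde\gamma\|_{C^1}\le C\|q\|_{C^1}$. In particular $\beta$ stays in $\Omega'$, and
\[
|\dot\beta(0)-\dot\gamma_p(0)|=|\exp_x^{-1}\beta(1)-\exp_x^{-1}y|\le C\|q\|_{C^1}.
\]
A second application of Gronwall's inequality gives $\|\tilde\gamma-\gamma_p\|_{C^1}\le C\|q\|_{C^1}$. Hence
\[
F(u+q)(p)=\int_{\tilde\gamma}u\,ds+\int_{\tilde\gamma}q\,ds\ge F(u)(p)+I_uq(p)-C\|q\|_{C^1}^2 .
\]

(ii) We may assume $\|q\|_{C^1}=1$. For $t=\pm\varepsilon^{1/2}$, part (i) gives
\[
F(u)(p)+\varepsilon+t\int_\gamma q\,ds\ge F(u+tq)(p)\ge F(u)(p)+tI_uq(p)-C\varepsilon .
\]
The two signs together give the claim.
\end{proof}

For a fixed smooth metric, estimates of the next type are known \cite{SU,AS}. We follow the same ellipticity and compactness argument, but give the details because we need uniformity at regularity $C^4$. Injectivity comes from the Mukhometov--Beylkin estimate, in the form of \cite[Theorem 1.2]{TZ}: simple $C^3$ slownesses $u_1,u_2$ that equal $1$ outside a fixed smooth subdomain $\Omega_0\Subset\Omega$ satisfy
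\begin{equation}\label{eq:muk}
\|u_1-u_2\|\le C\|F(u_1)-F(u_2)\|_{H^1(P)} .
\end{equation}
Here $C$ depends only on the domains and on positive lower bounds for $u_1,u_2$ and for the differentials of their exponential maps.

\begin{Lem}\label{lem:stab}
If $\varepsilon_0$ is small enough, then for all $u\in\cN$ and all continuous $q$ supported in $B_1$,
\[
c\|q\|_{H^{-1/2}(\R^d)}\le\|I_uq\|_{L^2(\nu)}\le C\|q\|_{H^{-1/2}(\R^d)} .
\]
\end{Lem}

\begin{proof}
\emph{Step 1: the normal operator.} Let $\tau(x,y)$ be the distance of $u^2dx^2$. Let $J(x,y)$ be the volume density at $y$ in normal coordinates centred at $x$, so that
\[
J(x,y)^{-1}=(u(x)/u(y))^d\,|\det D_y\exp_x^{-1}y| .
\]
With respect to $dS(x)\,dS(y)$, the measure $\mu_u$ has density
\[
|\mathbb S^{d-1}|^{-1}\cos\vartheta_x\cos\vartheta_y\,\tau^{1-d}J^{-1},
\]
where $\vartheta_x,\vartheta_y$ are the acute angles between the ray and the boundary normals. Rays are straight outside $B_1$, so this density is bounded above and below on the rays that meet $B_2$. Hence the norms of $I_uq$ in $L^2(\mu_u)$ and $L^2(\nu)$ are uniformly equivalent when $q$ is supported in $B_2$.

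Let $q,\tilde q\in C_c(\Omega)$, and put $f=u^{(d-1)/2}q$ and $\tilde f=u^{(d-1)/2}\tilde q$. Apply \eqref{eq:santalo} with $G(x,\zeta)$ equal to $(q/u)(x)$ times the value of $I_u\tilde q$ on the ray through $(x,\zeta)$. Passing from geodesic polar coordinates at $x$ to the variable $y$ gives
\begin{equation}\label{eq:normal}
\ip{I_uq}{I_u\tilde q}_{L^2(\mu_u)}=\frac2{|\mathbb S^{d-1}|}\ip f{(\Lambda+\cR_u)\tilde f}.
\end{equation}
Here, with $r=|x-y|$, the operators $\Lambda$ and $\cR_u$ have the symmetric kernels $r^{1-d}$ and $r^{1-d}(A-1)$, where
\[
A(x,y)=\big(u(x)u(y)r^2/\tau^2\big)^{(d-1)/2}J^{-1}.
\]

\emph{Step 2: $\cR_u$ gains two derivatives.} Since $\nabla_y\tau^2=-2u(y)^2\exp_y^{-1}x$, the function $\tau^2$ is uniformly $C^4$ in $y$. The function $J$ is uniformly $C^2$ in $y$. The standard expansions at the diagonal are
\[
\tau^2=u(x)^2r^2+u(x)\big(\nabla u(x)\cdot(y-x)\big)r^2+O(r^4),\qquad J=1+O(r^2).
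\]
The first says that $\tau^2-u(x)u(y)r^2=O(r^4)$. By Taylor's formula, a $C^k$ function of $y$ that is $O(r^k)$ has $j$-th derivatives of size $O(r^{k-j})$ for $j\le k$. Consequently $|\nabla_y^j(A-1)|\le Cr^{2-j}$ for $j\le2$.

So the $j$-th derivatives of the kernel of $\cR_u$ are $O(r^{3-d-j})$ for $j\le2$. These bounds are integrable, and no boundary terms arise at $r=0$ when differentiating twice. By Schur's test, $\chi\cR_u\chi:L^2\to H^2$ is uniformly bounded for each $\chi\in C_c^\infty(\Omega)$. By symmetry it maps $H^{-2}\to L^2$, and by interpolation $H^{-1}\to H^1$.

The operator $\Lambda$ is the Fourier multiplier $c|\xi|^{-1}$. Therefore $\ip f{\Lambda f}\asymp\|f\|_{H^{-1/2}}^2$ for $f$ supported in $B_2$. At low frequencies this uses $d\ge2$ and the bound $\sup_{|\xi|\le1}|\hat f(\xi)|\le C\|f\|_{H^{-1/2}}$. Multiplication by $u^{\pm(d-1)/2}$ is uniformly bounded on $H^{-1/2}$. Thus \eqref{eq:normal} proves the upper bound of the lemma, even for $q$ supported in $B_2$. It also gives
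\begin{equation}\label{eq:garding}
\|f\|_{H^{-1/2}}^2\le C\|I_uq\|_{L^2(\nu)}^2+C\|f\|_{H^{-1}}^2 .
\end{equation}

\emph{Step 3: compactness.} Suppose that the lower bound fails for every $\varepsilon_0$. Then there are $u_j\to u\in\Theta$ in $C^4$ and $q_j$ supported in $B_1$ such that $f_j=u_j^{(d-1)/2}q_j$ has norm one in $H^{-1/2}$, while $I_{u_j}q_j\to0$ in $L^2(\nu)$. Along a subsequence, $f_j\to f$ in $H^{-1}$. The limit is supported in $B_1$, and $f\ne0$ by \eqref{eq:garding}.

For $\varphi\in C_c^\infty(\Omega)$, the functions $\chi\cR_{u_j}\varphi$ converge pointwise to $\chi\cR_u\varphi$ and are bounded in $H^2$, so they converge in $H^1$. Passing to the limit in \eqref{eq:normal} with $\tilde f=\varphi$ gives
\[
\Lambda f=-\cR_uf\quad\text{in }\Omega .
\]
The right side is in $H^1_{\rm loc}(\Omega)$, and $\Lambda$ is elliptic of order $-1$, so $f\in L^2$. Then the right side is in $H^2_{\rm loc}(\Omega)$, so $f\in H^1$. Let $q=u^{-(d-1)/2}f$, and let $q^{(k)}$ be mollifications of $q$, supported in $B_2$ and converging to $q$ in $H^1$. By \eqref{eq:normal}, $I_uq^{(k)}\to0$ in $L^2(\nu)$.

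\emph{Step 4: injectivity.} Let $\psi$ be smooth and supported in $B_2$. The curve $\gamma_p(t)=\exp_x(t\exp_x^{-1}y)$ is $C^2$ in $(p,t)$, and $|\dot\gamma_p|\ge c$ if it meets $B_2$. Differentiating under the integral gives $|\nabla_pI_u\psi|\le CI_u(|\psi|+|\nabla\psi|)$. By the upper bound already proved, $\|I_u\psi\|_{H^1(P)}\le C\|\psi\|_{H^1}$. Hence $I_uq^{(k)}$ is a Cauchy sequence in $H^1(P)$, and its limit is zero.

For small $t$ the slowness $u+t\psi$ is simple. The function $F(u+t\psi)(p)$ is $C^2$ in $(t,p)$ off the diagonal of $P$, and does not depend on $t$ near the diagonal. Its $t$-derivative at $0$ is $I_u\psi$. Apply \eqref{eq:muk} to $u+t\psi$ and $u$, divide by $|t|$, and let $t\to0$. This gives $\|\psi\|\le C\|I_u\psi\|_{H^1(P)}$, with $C$ independent of $\psi$. Taking $\psi=q^{(k)}$ shows that $q=0$, a contradiction.
\end{proof}

\subsubsection{One Gauss--Newton step}

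Fix an integer $m>s+1$. For $K$ a power of two, let $W_K$ be the span of the tensor product B-splines of degree $m$, with knots $K^{-1}\mathbb Z^d$, whose supports lie in $B_1$. Then $W_K\subset W_{2K}$ and $\dim W_K\le CK^d$. We use the standard inverse estimates
\begin{equation}\label{eq:inverse}
\|v\|_{C^k}\le CK^{k+d/2}\|v\|\quad(k\le4),\qquad \|v\|\le CK^{1/2}\|v\|_{H^{-1/2}},\qquad v\in W_K .
\end{equation}
Moreover, for large $K$ and each $\udag\in\Theta$ there is $u_K\in1+W_K$ with
\begin{equation}\label{eq:approx}
\begin{aligned}
\|\udag-u_K\|_{H^t}&\le CK^{t-s}&&(t=-\tfrac12,\,0),\\
\|\udag-u_K\|_{C^k}&\le CK^{k+d/2-s}&&(k\le4).
\end{aligned}
\end{equation}
One takes for $u_K-1$ the projection of $\udag-1$ associated with a sufficiently regular biorthogonal spline wavelet basis \cite[Chapters 2--3]{Co}. The dual functions have compact support, so this projection lies in $W_K$ for large $K$.

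A \emph{step at resolution $K$} takes a current estimate $u\in1+W_K$ and $n_K:=\lceil K^{2s+d+1}\rceil$ new observations. For each of them it computes, from $u$ and $p_i$ alone, a curve $\beta_i\in\Gamma_{p_i}$ with $\int_{\beta_i}u\,ds\le F(u)(p_i)+n_K^{-2}$. It returns
\begin{equation}\label{eq:GN}
u^+\in\argmin_{v\in1+W_K}\sum_i\Big(Y_i-\int_{\beta_i}v\,ds\Big)^2 .
\end{equation}
Since $F(u)+I_u(v-u)=I_uv$, this is a Gauss--Newton step with inexact rays, regularized by projection. Put $\eta:=(s-d-3)/2>0$.

\begin{Lem}\label{lem:step}
Let Assumption \ref{ass:smooth} hold and let $K$ be sufficiently large. Let $u\in1+W_K$ be fixed, with $\|u-\udag\|\le K^{\eta-s}$. Then there is an event $\mathcal A$ of probability at least $1-C/K$ on which $u^+$ is unique, and
\[
\E\big[\|u^+-\udag\|^2\mathbf 1_{\mathcal A}\big]\le CK^{-2s}.
\]
\end{Lem}

\begin{proof}
By \eqref{eq:inverse} and \eqref{eq:approx}, both $u-u_K$ and $u-\udag$ have $C^k$-norm at most $CK^{k+d/2+\eta-s}$. For $k=4$ the exponent is at most $-\eta$, so $u\in\cN$ for large $K$. For $k=1$ we get $\|u-\udag\|_{C^1}^2\le CK^{-s-1}$.

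Write $n=n_K$, $I=I_u$ and $Tv=(\int_{\beta_i}v\,ds)_{i\le n}$. Let $|z|_n^2=n^{-1}\sum_iz_i^2$, and identify functions on $P$ with their values at the $p_i$. For $v\in W_K$, Lemma \ref{lem:stab} and \eqref{eq:inverse} give
\[
\|v\|\le CK^{1/2}\|Iv\|_{L^2(\nu)},\qquad \sup_P|Iv|^2\le CK^{d+1}\|Iv\|_{L^2(\nu)}^2 .
\]
We use the following case of the matrix Chernoff inequality \cite[Theorem 1.1]{Tr}. If $\sup|g|^2\le L\|g\|_{L^2(\nu)}^2$ on a $D$-dimensional space of functions, then $|g|_n^2\ge\frac12\|g\|^2_{L^2(\nu)}$ on the whole space with probability at least $1-De^{-n/(8L)}$. Let $\mathcal A$ be this event for the space $I(W_K)$. It depends only on the design, and
\[
\Prob(\mathcal A^c)\le CK^de^{-cK^{2s}}\le C/K .
\]
Lemma \ref{lem:taylor}(ii) gives $|Tv-Iv|_n\le Cn^{-1}K^{1+d/2}\|v\|$. Hence, on $\mathcal A$ and for large $K$,
\begin{equation}\label{eq:design}
|Tv|_n\ge cK^{-1/2}\|v\|,\qquad v\in W_K .
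\end{equation}

Next, the two parts of Lemma \ref{lem:taylor} yield
\begin{align*}
F(\udag)(p_i)&=F(u)(p_i)+I(\udag-u)(p_i)+O(K^{-s-1}),\\
(Tu_K)_i&=F(u)(p_i)+I(u_K-u)(p_i)+O(n^{-1}).
\end{align*}
So $Y-Tu_K=\sigma\xi+z$ with $z_i=I(\udag-u_K)(p_i)+O(K^{-s-1})$. By Lemma \ref{lem:stab} and \eqref{eq:approx}, $\E|z|_n^2\le CK^{-2s-1}$.

Let $\Pi$ be the orthogonal projection of $\R^n$ onto $T(W_K)$. It depends only on the design, so $\E|\Pi\xi|_n^2\le\dim W_K/n\le CK^{-2s-1}$. By \eqref{eq:GN} we have $T(u^+-u_K)=\Pi(\sigma\xi+z)$. Now \eqref{eq:design} gives $\E[\|u^+-u_K\|^2\mathbf 1_{\mathcal A}]\le CK^{-2s}$, and \eqref{eq:approx} finishes the proof.
\end{proof}

\subsubsection{The hybrid method and its optimality}

Let $K_-$ and $K_+$ be the largest powers of two with
\begin{equation}\label{eq:levels}
K_-^{2s}\le N^{1/(4d-2)},\qquad K_+^{2s+d+1}\le N/8 .
\end{equation}
For large $N$ we have $K_-\le K_+$. The hybrid method first runs the dynamic method on $\lfloor N/2\rfloor$ observations. It projects the result in $L^2$ onto $1+W_{K_-}$, where a numerical error of size $K_-^{-s}$ is allowed. It then takes one step \eqref{eq:GN} at each resolution $K=K_-,2K_-,\dots,K_+$. These steps use $\sum_Kn_K\le4K_+^{2s+d+1}\le N/2$ observations. Call the output $\hat u^{\,\rm hyb}_N$.

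\begin{thm}\label{thm:hybrid}
Let Assumption \ref{ass:smooth} hold. For all large $N$ and every $\udag\in\Theta$ there is an event $\mathcal E$ such that
\[
\Prob(\mathcal E)\ge1-CN^{-c},\qquad
\E\big[\|\hat u^{\,\rm hyb}_N-\udag\|^2\mathbf 1_{\mathcal E}\big]\le CN^{-\frac{2s}{2s+d+1}} .
\]
In particular, for every $t>0$,
\[
\sup_{\udag\in\Theta}\Prob\Big(\|\hat u^{\,\rm hyb}_N-\udag\|>tN^{-\frac s{2s+d+1}}\Big)\le Ct^{-2}+CN^{-c}.
\]
\end{thm}

\begin{proof}
Call the input $u$ of the step at resolution $K$ \emph{good} if $\|u-\udag\|\le K^{\eta-s}$. By Theorem \ref{thm:seq}, \eqref{eq:approx} and \eqref{eq:levels}, the first input has mean squared error at most $CK_-^{-2s}$. By Markov's inequality it is good with probability at least $1-CK_-^{-2\eta}$.

Each step uses observations that are independent of its input. Conditionally on the past, if the input at resolution $K$ is good, Lemma \ref{lem:step} and Markov's inequality show that the input at resolution $2K$ is good with probability at least $1-C(K^{-1}+K^{-2\eta})$.

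Let $\mathcal E$ be the event that all inputs are good and that the event $\mathcal A$ of each step occurs. Summing over the dyadic resolutions gives $\Prob(\mathcal E^c)\le C(K_-^{-1}+K_-^{-2\eta})\le CN^{-c}$. Lemma \ref{lem:step} at resolution $K_+$ gives the moment bound, and the last claim follows from Markov's inequality.
\end{proof}

No estimator has a better rate, even on a small neighbourhood of a known medium.

\begin{thm}\label{thm:lower}
Let Assumption \ref{ass:smooth} hold, and let the $\xi_i$ be standard Gaussian and independent of the design. Suppose that, for some $u_0$ and $R_0>0$, the set $\Theta$ contains $u_0+q$ for all smooth $q$ supported in $B_0$ with $\|q\|_{H^s}\le R_0$. Then, for all large $N$,
\[
\inf_{\tilde u}\sup_{\udag\in\Theta}\Prob\Big(\|\tilde u-\udag\|\ge cN^{-\frac s{2s+d+1}}\Big)\ge c,
\]
where the infimum is over all estimators based on $N$ observations.
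\end{thm}

\begin{proof}
Let $K=N^{1/(2s+d+1)}$, and let $\psi=\partial_1\psi_0\neq0$ with $\psi_0\in C_c^\infty((0,1)^d)$. Choose $D\asymp K^d$ cubes $K^{-1}(k+[0,1]^d)$, $k\in\mathbb Z^d$, inside $B_0$. For $\omega\in\{0,1\}^D$ and $0<t<1$ put
\[
q_\omega(x):=tK^{-s}\sum_k\omega_k\psi(Kx-k).
\]
Then $\|q_\omega\|_{H^j}\le CtK^{j-s}$ for integers $-1\le j\le\lceil s\rceil$, and by interpolation for real $j$ in this range. Hence $u_0+q_\omega\in\Theta$ if $t$ is small. Also $\|q_\omega\|_{C^1}\le CtK^{1-s}$. Lemmas \ref{lem:taylor} and \ref{lem:stab} give
\[
\|F(u_0+q_\omega)-F(u_0)\|_{L^2(\nu)}\le CtK^{-s-1/2}+Ct^2K^{2-2s}\le CtK^{-s-1/2}.
\]
The Kullback--Leibler divergence between the corresponding laws of the data is therefore at most $Ct^2NK^{-2s-1}\le Ct^2D$.

By the Varshamov--Gilbert bound there are more than $2^{D/8}$ vectors $\omega$, including $0$, at mutual Hamming distance at least $D/8$. The corresponding media are at mutual $L^2$-distance at least $ctK^{-s}$. Fix $t$ so small that the divergences are at most $\frac1{16}\log2^{D/8}$. The claim then follows from the testing bound \cite[Theorem 2.5]{Ts}.
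\end{proof}

\begin{rem}
In \cite{TZ} the logarithm of the travel time is observed with Gaussian noise of known variance. After exponentiating and dividing by a constant, such data have the form \eqref{eq:model}, so Theorem \ref{thm:hybrid} applies. So does the proof of Theorem \ref{thm:lower}, because the travel times of two media in $\Theta$ are bounded below wherever they differ. For the Euclidean ball, the minimax rate in the model of \cite{TZ} is therefore the same.
\end{rem}

\subsection{Summary of algorithms}\label{sec:alg}

The dynamic method needs only $\Omega$, $a$ and $b$. The hybrid method also needs $s$ and $B_1$. Neither uses the noise level or any quantitative measure of simplicity.

\medskip
\noindent\textbf{Algorithm 1 (dynamic method).} Choose $\hat u_1\in\U$. For $n=1,2,\dots$:
\begin{enumerate}
\item Collect the new data and form $Z_n$.
\item Trace rays in $M_{h_n}\hat u_n$ and select $(\pi_n,\gamma_n,\theta_n)$ according to \eqref{eq:choice}.
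\item Compute $\hat u_{n+1}$ from \eqref{eq:update}.
\end{enumerate}

\medskip
\noindent\textbf{Algorithm 2 (hybrid method).} Define $K_\pm$ by \eqref{eq:levels}.
\begin{enumerate}
\item Run Algorithm 1 for $\lfloor N/2\rfloor$ steps and project the result onto $1+W_{K_-}$.
\item For $K=K_-,2K_-,\dots,K_+$, collect $n_K$ observations and take the step \eqref{eq:GN}.
\end{enumerate}

\medskip
So that Algorithm 2 is defined for all data, we add two safeguards. Rays are traced in the current estimate truncated to $[a/2,2b]$. The algorithm stops and returns the current estimate if one of its B-spline coefficients exceeds $N$ in modulus, or if \eqref{eq:GN} has more than one solution. For large $N$ neither safeguard is active on the event $\mathcal E$, since good inputs are uniformly close to $\udag$ and \eqref{eq:design} holds.

\section{Numerical realization and cost}\label{sec:num}

We now check that no hard subproblem is hidden in the ray tracing or in \eqref{eq:choice}. Let $\Omega$ be the unit ball, let $X(x)=-2x$ on $\Ob$, and let $\hat u_1$ be constant. As cells we take products of radial projections of uniform grids on the faces of a cube, and we take $Z_n$ constant on cells, as in Sections \ref{sec:fixed} and \ref{sec:seq}. We count arithmetic operations on real numbers, comparisons and extractions of roots.

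\begin{Lem}[Ray tracing]\label{lem:ray}
Let $v:\Ob\to[a/2,2b]$ be $L$-Lipschitz with $L\ge1$, let $p\in P$, and let $0<\varepsilon<1$. One can compute a polygon $\gamma\in\Gamma_p$ with $\int_\gamma v\,ds\le F(v)(p)+\varepsilon$, and the value of this integral to accuracy $\varepsilon$. The number of operations, and of evaluations of $v$ to accuracy $c\varepsilon$, is polynomial in $L/\varepsilon$.
\end{Lem}

\begin{proof}
A shortest curve has Euclidean length at most $C$. Cut it into $k$ arcs of equal length and replace each arc by its chord. This increases the travel time by at most $CL/k$. Moving the interior vertices to a $k^{-2}$-net of $\Ob$ adds at most $CL/k$ more. Choose $k$ of order $L/\varepsilon$ so that the total is at most $\varepsilon/2$.

Form the complete graph on the $O(k^{2d})$ net points and the two endpoints. Compute the integral of $v$ along each edge by a Riemann sum with relative error $c'\varepsilon$. For small $c'$, Dijkstra's algorithm returns a polygon with the required properties.
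\end{proof}

\begin{thm}\label{thm:cost}
The first $n$ steps of Algorithm 1, and the evaluation of $\hat u_{n+1}$ at a point, can be carried out in a number of operations polynomial in $n$. Algorithm 2 can be carried out in a number of operations polynomial in $N$. The degrees of these polynomials depend only on $d$.
\end{thm}

\begin{proof}
We store the polygons $\gamma_k$ and the bits $\theta_k$. By Lemma \ref{lem:ray}, applied as below, $\gamma_k$ has a number of edges polynomial in $k$. The integral defining $w_k(x')$ has a closed form on each edge. So \eqref{eq:update} evaluates $\hat u_n$ at polynomial cost, without reference to earlier iterates.

Each $w_k$ is $Ch_k^{-d-1}$-Lipschitz, and the truncated root in \eqref{eq:update} is a Lipschitz function because $a>0$. Thus $\hat u_n$ is $Ch_n^{-d-1}$-Lipschitz, and a Riemann sum evaluates $v_n=M_{h_n}\hat u_n$ to accuracy $ch_n$ at polynomial cost.

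Take a $ch_n$-net in each cell, and apply Lemma \ref{lem:ray} at each net point with $v=v_n$, $L=C/h_n$ and $\varepsilon=h_n/8$. Select the net point at which $Z_n$ minus the computed travel time is largest, and put $\theta_n=1$ exactly when this difference is positive. Since $Z_n$ is constant on cells and $F(v_n)$ is $C$-Lipschitz, this choice satisfies \eqref{eq:choice} if $c$ is small. This proves the first claim.

In Algorithm 2, the projection requires inner products of a Lipschitz function with B-splines, to polynomial accuracy. These are again Riemann sums, and the Gram matrix of the normalized B-splines is uniformly well conditioned. By the safeguards, the input of each later step has Lipschitz constant at most $CNK\le CN^2$. So Lemma \ref{lem:ray} produces the curves $\beta_i$ at polynomial cost. B-splines are integrated exactly along polygons, and \eqref{eq:GN} is a linear least squares problem of polynomial size. There are $O(\log N)$ such steps.
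\end{proof}

Combining Theorems \ref{thm:fixed} and \ref{thm:cost}, every admissible slowness in the ball is recovered from exact travel times to $L^2$-accuracy $\varepsilon$ in a number of operations polynomial in $1/\varepsilon$. The polynomial depends only on $d$, $a$ and $b$.

\section{Conclusion}\label{sec:conc}

We have shown that travel time tomography for simple isotropic media can be solved by a globally convergent iteration in every dimension. The construction follows the dynamic strategy of \cite{CILW}. Santal\'o's formula supplies the source condition, and Fermat's principle removes the need for a tangential cone condition or a good initial guess. For smooth media in the ball, the hybrid method attains the minimax rate in polynomial time.

Several questions remain. We have not carried out numerical experiments, and the polynomials in Section \ref{sec:num} have large degree; a practical code would use an eikonal solver instead of a complete graph. We do not claim that the exponent in Theorem \ref{thm:seq} is optimal, or that the condition $s>d+3$ is necessary. Adaptation to unknown $s$ is also left open. Finally, travel times are concave in an anisotropic metric too, but the volume is then no longer convex, so that case requires a different penalty.

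\end{document}
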